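\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\def \R {\mathbf{R}}
\def \Z {\mathbf{Z}}
\def \CC {\mathbf{C}}
\def \bd {\partial}
\def \x {\times}
\def \sw {\mathrm{SW}}
\def \BF {\mathrm{BF}}
\def \Pin {\mathrm{Pin}(2)}
\def \DD {\Delta}
\def \cC {\mathcal{C}}
\def \cD {\mathcal{D}}
\def \cE {\mathcal{E}}
\def \cF {\mathcal{F}}
\def \fs {\mathfrak{s}}
\def \fa {\mathfrak{a}}
\def \sign {\mathrm{sign}}
\def \out {\mathrm{out}}

\begin{document}

\title{Knots, Links, and the Bauer--Furuta Invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper determines the effect of knot surgery and link surgery on the stable cohomotopy invariant of Bauer and Furuta. We show that the Alexander polynomial formula of Fintushel and Stern \cite{FS} holds in stable homotopy, in every dimension of the moduli space and for every homologically essential torus of self-intersection $0$.

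We begin by writing the invariant as a Laurent polynomial. All $4$-manifolds are smooth, connected and oriented. Let $X$ be closed, with $H_1(X;\Z)=0$ and $b=b^+(X)\ge1$. We identify spin$^c$ structures with characteristic classes $\kappa\in H^2(X;\Z)=H_2(X;\Z)$ and put
\[ k(\kappa)=\tfrac18(\kappa^2-\sign(X)),\qquad d(\kappa)=2k(\kappa)-b-1 .\]
These are the complex index of the Dirac operator and the expected dimension of the Seiberg--Witten moduli space. The monopole map defines an $S^1$-equivariant stable homotopy class \cite{BF}
\[ \BF_X(\kappa)\in\{S^{k(\kappa)\CC},S^{b}\}^{S^1}, \]
where one stabilizes by copies of $\R$ and $\CC$. If $b>1$ and $d(\kappa)=0$, this group is $\Z$ and the class is $\sw_X(\kappa)$. In general it carries more information. For example, it is nonzero for $K3\#K3$, whose Seiberg--Witten invariants vanish \cite{B}. Only finitely many of these classes are nonzero, and we set
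\[ \BF_X=\sum_\kappa \BF_X(\kappa)\exp(\kappa). \]
Reversing the orientation of $H^+(X)$ changes $\BF_X$ by an overall sign. The formulas in this introduction hold for a suitable choice of that orientation.

Let $T\subset X$ be an embedded torus with $[T]\neq0$ and $[T]^2=0$, and let $t=\exp(2[T])$. We shall see that $\BF_X(\kappa)=0$ unless $\kappa\cdot[T]=0$. For such $\kappa$ we have $k(\kappa+2[T])=k(\kappa)$, so $\BF_X$ can be multiplied by integral Laurent polynomials in $t$. As in \cite{FS}, an \emph{$A$-polynomial} is an integral Laurent polynomial with $P(t)=P(t^{-1})$ and $P(1)=\pm1$.

\begin{thm}\label{introthm}
Let $X$ be a closed simply connected $4$-manifold, and let $T\subset X$ be a torus of self-intersection $0$ with simply connected complement. For each $A$-polynomial $P$ there is a $4$-manifold $X_P$ homeomorphic to $X$ with
\[ \BF_{X_P}=\BF_X\cdot P(t). \]
\end{thm}

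Theorem 1.1 of \cite{FS} is the corresponding statement for the integer invariant, with $b^+>1$ and with $T$ a fiber in a cusp neighborhood. It gives exotic structures only when $\sw_X\ne0$, and thus only when $b^+$ is odd.

\begin{cor}
If $X$ is as in Theorem~\ref{introthm} and $\BF_X\ne0$, then $X$ has infinitely many smooth structures.
\end{cor}
\begin{proof}
Let $S$ be the support of $\BF_X$. Choose $q$ so large that the sets $S+2qj[T]$, $j\in\Z$, are disjoint. For $P=\sum_{|j|\le n}(-1)^jt^{qj}$, the support of $\BF_{X_P}$ has $(2n+1)|S|$ elements.
\end{proof}

The manifolds $X_P$ come from knot surgery, but our formula covers every replacement of a neighborhood of $T$ by a manifold with the same homology. A \emph{homology $T^2\x D^2$} is a compact $4$-manifold $W$ with $\bd W=T^2\x\bd D^2$ such that $T^2\x\mathrm{pt}\to W$ is an isomorphism on integral homology and $\mathrm{pt}\x\bd D^2$ is nullhomologous. Fix an identification of a tubular neighborhood of $T$ with $T^2\x D^2$, let $X^\circ$ be the complement of its interior, and put
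\[ X_W=X^\circ\cup W. \]
The identity of the boundary extends to a map $W\to T^2\x D^2$. This gives a degree one homology equivalence $X_W\to X$, by which we identify the homology groups.

For a knot $K\subset S^3$, let $W_K$ be the product of $S^1$ with the exterior of $K$, the longitude playing the role of $\bd D^2$. Then $X_K=X_{W_K}$ is the knot surgery manifold. The gluings allowed in \cite{FS} correspond to the different identifications of the neighborhood of $T$. Here is our main theorem.

\begin{thm}\label{knotthm}
For each homology $T^2\x D^2$, $W$, there is an $A$-polynomial $P_W$ with the following property. If $X$ is closed with $H_1(X;\Z)=0$, and $T\subset X$ is any torus with $[T]\ne0$ and $[T]^2=0$, then
\[ \BF_{X_W}=\BF_X\cdot P_W(t). \]
For $W=W_K$ this polynomial is the symmetrized Alexander polynomial, so that
\[ \BF_{X_K}=\BF_X\cdot\DD_K(t). \]
\end{thm}

Theorem~\ref{introthm} follows. Indeed, if $X\setminus T$ is simply connected then $[T]\ne0$. Moreover $X_K$ is simply connected by van Kampen's theorem, hence homeomorphic to $X$ \cite{Fr}, and every $A$-polynomial is $\pm\DD_K$ for some knot $K$ \cite{S}. Theorem~\ref{knotthm} also shows that the $A$-polynomials are exactly the multipliers which such replacements produce.

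Fintushel and Stern conjectured that $X_K$ determines $K$. Theorem~\ref{knotthm} rules out one approach to this problem.

\begin{cor}
If $\DD_K=\DD_{K'}$, then $X_K$ and $X_{K'}$ have the same Bauer--Furuta invariants in all spin$^c$ structures, for every pair $(X,T)$ as in Theorem~\ref{knotthm}.
\end{cor}

The formula for links multiplies the contributions of several manifolds, and this multiplication takes place in the ring $\pi^s_*$ of stable homotopy groups of spheres. Let $N$ be a closed stably framed manifold of dimension $d=2k-b-1$. The framing gives a stable isomorphism $T(N\x S^1)\oplus\R^b\cong\CC^k$ along $N\x\{1\}$, which has a unique $S^1$-equivariant extension to $N\x S^1$. The equivariant Pontryagin--Thom construction then defines the \emph{transfer} homomorphism
\[ \tau:\pi^s_d\to\{S^{k\CC},S^b\}^{S^1}. \]
We apply $\tau$ to a formal series term by term.

Let $L\subset S^3$ be an oriented link with $n\ge2$ components. Let $T_j\subset X_j$, $j=1,\dots,n$, be tori with trivialized neighborhoods. The link surgery manifold $X(X_1,\dots,X_n;L)$ of \cite{FS} is the union of the $X_j^\circ$ with the product of $S^1$ and the exterior of $L$. Here $T_j$ is matched with the product of $S^1$ and the $j$th meridian, and the normal circle of $T_j$ with the $j$th boundary curve of a Seifert surface. Write $E(1)$ for the rational elliptic surface and $F$ for its fiber.

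\begin{thm}\label{linkthm}
To each closed $X$ and each torus $T\subset X$ with trivialized neighborhood and $H_1(X^\circ;\Z)=0$, one can assign a formal series $\cF_{X^\circ}$ over $H_2(X^\circ)$, with coefficients in $\pi^s_*$, so that
\begin{align*}
\BF_{X\#_{T=F}E(1)}&=\tau(\cF_{X^\circ}),\\
\BF_{X_1\#_{T_1=T_2}X_2}&=\tau(\cF_{X_1^\circ}\cdot\cF_{X_2^\circ}),\\
\BF_{X(X_1,\dots,X_n;L)}&=\tau\Bigl(\DD_L(t_1,\dots,t_n)\cdot\prod_{j=1}^n\cF_{X_j^\circ}\Bigr).
\end{align*}
Here $t_j=\exp(2[T_j])$ and $\DD_L$ is the symmetrized multivariable Alexander polynomial. The series are pushed forward to the homology of the closed manifold.
\end{thm}

The proofs also restrict the invariants of any manifold containing an essential torus.

\begin{cor}\label{etacor}
If $(X,T)$ is as in Theorem~\ref{knotthm}, then each $\BF_X(\kappa)$ lies in the image of $\tau$. Its underlying nonequivariant class is a multiple of the Hopf map $\eta$, and is zero when $k(\kappa)$ is odd.
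\end{cor}

For the integer invariants, gluing along $T^3$ was developed by Morgan, Mrowka and Szab\'o \cite{MMS}, by Meng and Taubes \cite{MT}, and by Taubes \cite{T}. Their work removes the cusp hypothesis from the integer formula; see \cite{F}. When $T$ lies in a connected summand whose Bauer--Furuta invariant is concentrated in dimension $0$ before and after surgery, the formula for $\BF_{X_K}$ follows from the integer formula and Bauer's theorem \cite{B}. Manolescu \cite{M1} proved a gluing theorem along rational homology spheres, and Khandhawit, Lin and Sasahira \cite{KLS2} extended it to general $3$-manifolds. The latter authors propose knot surgery and fiber sum as applications, but their computations of Floer spectra of flat manifolds \cite{KLS1} exclude $T^3$.

Our proof does not use the Floer spectrum of $T^3$. We use Taubes' idea \cite{T} of perturbing by a closed $2$-form which is cohomologically nontrivial on $T^3$. For a suitable flat metric the neck then carries one irreducible solution and no flow lines, so the moduli spaces become unions of products. This analysis is reviewed in Section~\ref{backgd}. In Section~\ref{framed} we show that the factors have stable framings and that the product decomposition respects them. The Alexander polynomials are then identified in Sections~\ref{knotproof} and~\ref{linkproof} by applying the theorems of \cite{FS} to the $K3$ surface and to $E(1)$.

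We close this introduction with the limits of these results. We do not treat $b_1(X)>0$, and we do not claim that $\cF_{X^\circ}$ is independent of the auxiliary choices made in defining it. One would also like a formula for the $\Pin$-equivariant invariant of a spin manifold. Our perturbation breaks that symmetry, and we obtain such a formula only when $T$ lies in a Gompf nucleus $N(2)$. This is done in Section~\ref{pin}.

\section{Background for the proofs of Theorems \ref{knotthm} and \ref{linkthm}}\label{backgd}

We follow the conventions of \cite{KM}, except that $F_A$ denotes the curvature on the determinant line. Given a closed real $2$-form $\omega$ and an imaginary self-dual form $\zeta$, we consider the equations
\begin{equation}\label{SW}
\tfrac12\rho\bigl((F_A-i\omega)^+-\zeta\bigr)=(\Phi\Phi^*)_0,\qquad D_A\Phi=0 .
\end{equation}

Let $Y=T^2\x\bd D^2=\R^3/\Z^3$, with $x_3$ the coordinate on $\bd D^2$. Fix a translation invariant metric for which the plane orthogonal to $\bd/\bd x_3$ is \emph{not} spanned by integer vectors. Put $\omega_0=\varepsilon\,dx_1\wedge dx_2$, with $\varepsilon>0$ small. On cylinders over $Y$ we always take $\omega=\omega_0$ and $\zeta=0$. There \eqref{SW} is the gradient flow of a perturbed Chern--Simons--Dirac functional, whose critical points are the solutions of
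\begin{equation}\label{SW3}
\tfrac12\rho(F_B-i\omega_0)=(\Psi\Psi^*)_0,\qquad D_B\Psi=0 .
\end{equation}

For a solution of \eqref{SW} on a region $\Omega$ bounded by slices of such cylinders, define the energy
\[ \cE(\Omega)=\frac14\int_\Omega(F_A-i\omega)\wedge(F_A-i\omega)-\int_{\bd\Omega}\langle\Phi,D_B\Phi\rangle . \]
We use three standard facts.
\begin{enumerate}
\item[(E1)] Energy is additive. On a cylinder it is twice the drop of the functional, so it is nonnegative and vanishes only for constant solutions.
\item[(E2)] On a fixed compact $\Omega$ the energy is bounded below. A sequence of solutions of bounded energy has a subsequence which converges smoothly in the interior, after gauge transformations.
\item[(E3)] A solution on a cylinder which stays sufficiently close to a nondegenerate critical point is, in a suitable gauge, within $Ce^{-\delta r}$ of it at distance $r$ from the ends of the cylinder. The constants do not depend on the length.
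\end{enumerate}
See \cite[\S4.5, \S5.1, Chapter 13, \S29.1]{KM}. For (E2), note that $\omega$ and $\zeta$ change the usual energy identity by terms at most linear in $F_A$. These are absorbed by the term $\int|F_A|^2$.

The next lemma is essentially part of the analysis in \cite{T}. We prove the form that we need.

\begin{lem}\label{neck}
Let $\varepsilon$ be sufficiently small.
\begin{enumerate}
\item[(a)] Over all spin$^c$ structures, \eqref{SW3} has exactly one solution $\fa$ up to gauge. It consists of the trivial connection and a nonzero constant spinor $\Psi_0$, and it is nondegenerate.
\item[(b)] Every finite energy solution on $\R\x Y$ is gauge equivalent to the constant solution $\fa$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) The Weitzenb\"ock formula and the maximum principle give $|\Psi|^2\le C\varepsilon$. Hence $|F_B|\le C'\varepsilon$, which forces $c_1=0$ when $\varepsilon$ is small. In this spin$^c$ structure $F_B$ is exact, so it is orthogonal to the harmonic form $i\omega_0$. The Weitzenb\"ock formula therefore gives, for \emph{every} configuration,
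\begin{multline}\label{squares}
\|D_B\Psi\|^2+\bigl\|\tfrac12\rho(F_B-i\omega_0)-(\Psi\Psi^*)_0\bigr\|^2\\
=\|\nabla_B\Psi\|^2+\bigl\|\tfrac12\rho(F_B)\bigr\|^2+\bigl\|(\Psi\Psi^*)_0+\tfrac12\rho(i\omega_0)\bigr\|^2 .
\end{multline}
At a solution, $B$ is flat and $\Psi$ is parallel and nonzero. So $B$ is trivial, and the last term determines the constant spinor $\Psi$ up to phase.

Suppose $(a,\psi)$ solves the linearized equations at $\fa$. The second order terms of \eqref{squares} give
\[ \nabla\psi+a\otimes\Psi_0=0,\qquad (\Psi_0\psi^*+\psi\Psi_0^*)_0=0 .\]
The second equation says that $\psi=\xi\Psi_0$ for an imaginary function $\xi$, and the first then says that $a=-d\xi$. Thus $(a,\psi)$ is tangent to the gauge orbit.

(b) By (a) and (E1)--(E3), the solution converges exponentially to $\fa$ at both ends. The spinor $\Psi_0$ determines a flat K\"ahler structure on $\R\x Y$ whose K\"ahler form is a multiple of $\omega_0^+$. Write $\Phi=(\alpha,\beta)\in\Omega^{0,0}\oplus\Omega^{0,2}$, normalized so that $\Psi_0=(1,0)$. With $a$ the connection on the first summand, the equations become
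\[ \bar\bd_a\alpha+\bar\bd_a^*\beta=0,\qquad F_a^{0,2}=c\,\bar\alpha\beta,\qquad i\Lambda F_a=c'(1-|\alpha|^2+|\beta|^2), \]
with $c,c'>0$. As in \cite{W}, apply $\bar\bd_a$ to the first equation and pair with $\beta$. Exponential decay justifies integration by parts, and we get
\[ c\,\|\bar\alpha\beta\|^2+\|\bar\bd_a^*\beta\|^2=0 .\]
Hence $a$ defines a holomorphic structure and $\alpha$ is holomorphic. Since $|\alpha|\to1$ at both ends, $\beta=0$ and the zero set of $\alpha$ is a compact complex curve, possibly empty.

The coordinate $r$ on $\R$ is pluriharmonic, so each irreducible component of this curve lies in a slice $\{r\}\x Y$. The complex structure takes $\bd/\bd r$ to a multiple of $\bd/\bd x_3$, which spans the kernel of $\omega_0$. The only complex lines tangent to a slice are therefore the planes orthogonal to $\bd/\bd x_3$. By the choice of metric, the foliation by these planes has no compact leaf. So $\alpha$ has no zeros.

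Now $u=\log|\alpha|^2$ tends to $0$ at both ends and satisfies $d^*du=c''(1-e^u)$ with $c''>0$. The maximum principle gives $u=0$. A holomorphic section of constant length is parallel, and (b) follows.
\end{proof}

A \emph{piece} is a compact $4$-manifold $Z$ with nonempty boundary, together with an orientation preserving identification of each boundary component with $Y$, a metric which is a product near the boundary, and a closed $2$-form $\omega$ equal to $\omega_0$ near the boundary. Let $Z^*$ be $Z$ with cylindrical ends attached.

A \emph{relative spin$^c$ structure} $\fs$ is a spin$^c$ structure on $Z^*$, identified over the ends with the one carrying $\fa$. The connection of $\fa$ trivializes the determinant line on the ends. So $\fs$ has a relative Chern class
\[ \kappa(\fs)\in H^2(Z,\bd Z)=H_2(Z). \]
Let $\cC(Z,\fs)$ be the affine space of configurations which differ from $\fa$ on the ends by an $L^2_4$ term. Let $M(Z,\fs)$ be the space of solutions of \eqref{SW} in $\cC(Z,\fs)$, modulo gauge transformations $g$ with $g-1\in L^2_5$. Since $\fa$ has trivial stabilizer, each finite energy solution on $Z^*$ gives a point in exactly one of these spaces.

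For $\gamma\in\cC(Z,\fs)$, let $\cD_\gamma$ be the linearization of \eqref{SW} together with the gauge fixing operator at $\gamma$. Because $\fa$ is irreducible and nondegenerate, $\cD_\gamma:L^2_4\to L^2_3$ is Fredholm for every $\gamma$, without weights. All solutions are irreducible. We fix a generic $\zeta$ supported in the interior of $Z$, so that $\cD_\gamma$ is onto at every solution. Then $M(Z,\fs)$ is a manifold of dimension $d(\fs)=\operatorname{ind}\cD_\gamma$.

The map $x\mapsto-x$ is an orientation reversing isometry of $Y$ which preserves $\omega_0$. We always glue boundary components of pieces by this map. The forms $\omega$ and the relative spin$^c$ structures then fit together, and the Chern class of the result is the sum of the images of the classes $\kappa(\fs)$. We have
\begin{equation}\label{dim}
d(\fs)=\tfrac14\bigl(\kappa(\fs)^2-2\,\mathrm{e}(Z)-3\,\sign(Z)\bigr).
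\end{equation}
Indeed, the difference between the two sides is additive under gluing and vanishes for closed manifolds. Gluing $T^2\x D^2$ to a copy of itself shows that it vanishes for $T^2\x D^2$. Capping off $\bd Z$ then shows that it vanishes for $Z$.

If a closed manifold $X$ is glued from pieces $Z_1,\dots,Z_m$, let $X(R)$ denote $X$ with necks of length $R$ inserted.

\begin{lem}\label{compact}
\begin{enumerate}
\item[(a)] Each $M(Z,\fs)$ is compact. Given $d$ and $C$, it is nonempty for only finitely many $\fs$ with $d(\fs)=d$ and $\kappa(\fs)\cdot\omega\ge-C$.
\item[(b)] Consider a sequence of solutions on $X(R)$ in a fixed spin$^c$ structure, with $R\to\infty$. Up to gauge, a subsequence converges on compact sets to finite energy solutions on the $Z_i^*$, with uniform exponential decay to $\fa$ along the necks.
\end{enumerate}
\end{lem}
\begin{proof}
In both cases the total energy is
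\[ -\pi^2\kappa^2-\pi\,\kappa\cdot\omega-\tfrac14\textstyle\int\omega\wedge\omega .\]
The last integral does not depend on $R$, since $\omega_0\wedge\omega_0=0$. So the total energy is bounded above along the sequences in question. By (E1) and (E2), so is the energy of each compact piece and of each subcylinder.

Suppose that unit cylinders whose distances from the compact pieces tend to infinity carried energy bounded away from zero. After translation, a subsequence would converge to a nonconstant finite energy solution on $\R\x Y$. This contradicts Lemma~\ref{neck}(b). By (E2) and Lemma~\ref{neck}(a), the solutions are therefore as close to $\fa$ as we wish beyond a fixed distance from the compact pieces. Now (E3) gives uniform exponential decay, and (E2) gives convergence on compact sets. This proves (b). On $Z^*$ it shows that, along a subsequence, $\fs$ is constant and the solutions converge in $\cC(Z,\fs)$. This proves (a).
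\end{proof}

Call $Z$ \emph{admissible} if $H^1(Z,\bd Z;\Z)=0$, or if $d(\fs)\le0$ for all $\fs$. For an admissible piece, each $M(Z,\fs)$ lifts to a compact submanifold $N(Z,\fs)\subset\cC(Z,\fs)$. In the second case the moduli space is a finite set. In the first case the gauge group is the vector space of imaginary $L^2_5$ functions, and a principal bundle with this group has a smooth section. We fix such lifts.

Let $C\subset\cC(Z,\fs)$ be a compact convex set containing $N(Z,\fs)$. Choose a finite dimensional space $V$ of compactly supported smooth sections such that
\[ \cD_\gamma\oplus V:(v,w)\mapsto\cD_\gamma v+w \]
is onto for all $\gamma\in C$. The kernels form a vector bundle $E\to C$.

We now state the standard gluing theorem at an irreducible nondegenerate critical point. Take data $N_i$, $C_i$, $V_i$, $E_i$ for $(Z_i,\fs_i)$, and put $V=\bigoplus V_i$. For $\gamma=(\gamma_i)\in\prod C_i$, let $\gamma^\#$ be the configuration on $X(R)$ obtained by cutting off each $\gamma_i-\fa$ along the necks.

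\begin{prop}\label{standard}
Suppose $H_1(X;\Z)=0$ and the $Z_i$ are admissible. Fix $\kappa$, and consider the tuples $(\fs_i)$ with $\sum\kappa(\fs_i)=\kappa$ and all $N_i$ nonempty. For large $R$ the following hold.
\begin{enumerate}
\item[(a)] For $\gamma\in\prod C_i$, the operator $\cD_{\gamma^\#}\oplus V$ has a right inverse bounded independently of $R$. Cutting off and projecting to its kernel $E^\#$ is an isomorphism $\bigoplus E_i\to E^\#$. The correction made by the projection tends to $0$ as $R\to\infty$.
\item[(b)] For $\gamma\in\prod N_i$ there are solutions $\gamma^\#+\xi(\gamma)$, where $\xi$ and its first derivative in $\gamma$ tend to $0$ in $L^2_4$ as $R\to\infty$. The moduli space $M(X(R),\kappa)$ is regular and has no reducibles, and these solutions give a diffeomorphism
\[ \coprod_{(\fs_i)}\ \prod_i N_i\longrightarrow M(X(R),\kappa). \]
\end{enumerate}
\end{prop}

There are finitely many such tuples by Lemma~\ref{compact}(a). Part (a) is linear gluing along a neck on which the operator is invertible \cite[\S3.3]{D}. For (b), the same linear theory with $V=0$ gives uniformly bounded right inverses, and the error made by cutting off tends to $0$. The implicit function theorem then produces $\xi$, together with all solutions within a fixed distance of the $\gamma^\#$. By Lemma~\ref{compact}(b) there are no others. See \cite[Chapter 4]{D} for the method, and \cite[Chapters 18--19]{KM} and \cite[\S4.5]{N} for the Seiberg--Witten equations. The form $\omega$ is a constant term in the equations and plays no part in these estimates.

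\section{A gluing theorem in stable homotopy}\label{framed}

Let $N=N(Z,\fs)$, and let $C$, $V$ and $E$ be as above. Identifying $\ker\cD_\gamma$ with the tangent space of the moduli space gives an exact sequence
\begin{equation}\label{seq}
0\to TN\to E|_N\to V\to0 .
\end{equation}
Since $C$ is contractible, $E$ has a trivialization which is unique up to homotopy once an orientation is chosen. Thus an orientation of the determinant line $\det\cD$ over $\cC(Z,\fs)$ gives $N$ a stable framing. Enlarging $C$ or $V$ does not change it.

The same construction frames a lift of a regular moduli space of irreducible solutions on a closed manifold. There we use the standard orientation of $\det\cD$. It is obtained by scaling the spinor to zero and using the complex orientation for the Dirac operator and the given orientation of $H^+$.

\begin{lem}\label{PT}
Let $X$ be closed with $H_1(X;\Z)=0$. Suppose that the moduli space of \eqref{SW} for $\kappa$ is regular, has no reducibles, and has a lift $N$ to the configuration space. Then $\BF_X(\kappa)=\pm\tau[N]$, with a sign independent of $\kappa$.
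\end{lem}
\begin{proof}
Fix a base connection $A_0$. An isotopy through gauge transformations moves $N$ into the Coulomb slice and does not change its framed bordism class. Let $f$ be the map which sends $(A_0+a,\Phi)$ to the two expressions in \eqref{SW} together with $-d^*a$, regarded as a function of mean zero. Its zero set is $N\x S^1$. It differs from the monopole map of \cite{BF} by an $S^1$-invariant constant. Since preimages of bounded sets are bounded, it represents $\BF_X(\kappa)$.

Write $f=\ell+q$, with $\ell$ linear and $q$ a polynomial map which factors through the compact inclusion $L^2_4\subset L^2_3$. Let $p_U$ be the projection to a large finite dimensional invariant subspace $U$ of the target. As $U$ grows, $(1-p_U)q$ and its derivative tend to $0$ uniformly on bounded sets. So, inside a large ball, the zero sets in the linear homotopy from $f$ to $\ell+p_Uq$ are all regular. The last one is the zero set of the finite dimensional approximation $\ell^{-1}(U)\to U$ which defines $\BF_X(\kappa)$. It follows that $\BF_X(\kappa)$ is the Pontryagin--Thom class of $N\x S^1$, framed by trivializing the bundle $\ker(Df\oplus U)$ equivariantly over the cone from the origin. This equivariant framing is determined by its restriction to $N\x\{1\}$.

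It remains to compare $Df$ with $\cD$. The gauge fixing component of $\cD$ is $-d^*a+h$, where $h=i\operatorname{Re}\langle i\Phi,\phi\rangle$ for a tangent vector $(a,\phi)$. Let $\bar h$ be the mean value of $h$, and consider
\[ -d^*a+s(h-\bar h)+\bar h,\qquad 0\le s\le1 .\]
Suppose that this vanishes on an infinitesimal gauge transformation $(-d\xi,\xi\Phi)$. Taking mean values gives $\bar h=0$, and then $d^*d\xi+s|\Phi|^2\xi=0$. So $\xi$ is constant, and $\bar h=0$ forces $\xi=0$. Each of these conditions therefore defines a slice at the points of $N$, and the framing is unchanged during the homotopy. At $s=0$ the operator is $(Df,\bar h)$, and $\bar h$ is a positive multiple of $i$ on the generator $(0,i\Phi)$ of the circle action. Hence the framing of $N\x S^1$ along $N\x\{1\}$ is that of $N$ with this generator adjoined, as in the definition of $\tau$. The complex summands have even real dimension, so the sign coming from ordering conventions does not depend on $\kappa$.
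\end{proof}

Proposition~\ref{standard}(a) identifies the product of the determinant lines of the pieces with the determinant line of $X$. We next choose orientations compatible with this identification.

\begin{lem}\label{orient}
For each piece $Z$ one can orient $\det\cD$ on all the spaces $\cC(Z,\fs)$ so that the following holds. For any closed $X$ glued from pieces $Z_i$, the product orientation and the standard orientation differ by a sign independent of the $\fs_i$. Moreover, the parity of $d(\fs)$ depends only on $Z$.
\end{lem}
\begin{proof}
For each $\fs$ choose a configuration with the following properties. On $[0,\infty)\x\bd Z$ it is independent of $\fs$, and on $[2,\infty)\x\bd Z$ it equals $\fa$. The spinor vanishes on $Z\cup([0,1]\x\bd Z)$. On $[0,1]\x\bd Z$ the connection is pulled back from a flat connection on $Y$ whose Dirac operator is invertible.

Where the spinor vanishes, $\cD$ is the direct sum of an operator on forms and a complex linear Dirac operator. We may therefore lengthen $[0,1]\x\bd Z$ for the Dirac summand alone, through Fredholm operators. Linear gluing along this neck gives
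\[ \det\cD\cong\det{}_{\R}(D_{\fs})\otimes\det\cD^{\out}_Z . \]
Here $D_\fs$ is a complex Dirac operator on $Z$ with cylindrical ends. The operator $\cD_Z^{\out}$ acts on forms on $Z^*$ and spinors on $\R\x\bd Z$, and does not depend on $\fs$. This proves the statement about parity. Give the first factor its complex orientation, and orient the second once and for all.

The same operation on $X(R)$ gives
\[ \det\cD\cong\bigotimes_i\det{}_{\R}(D_{\fs_i})\otimes\det\cD_X^{\out}, \]
where $\cD_X^{\out}$ does not depend on the $\fs_i$. Linear gluings along disjoint necks commute, and the necks on which the configuration equals $\fa$ involve only the operators $\cD^{\out}$. So the product orientation is the complex orientation times an orientation of $\det\cD_X^{\out}$ which is independent of the $\fs_i$. The standard orientation has the same form, because scaling the spinor to zero changes only $\cD_X^{\out}$ and the gluing of Dirac operators is complex linear.
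\end{proof}

For an admissible piece, with these orientations, define
\[ \cF_Z=\sum_{\fs}\,[N(Z,\fs)]\,\exp(\kappa(\fs)),\qquad [N(Z,\fs)]\in\pi^s_{d(\fs)} .\]
By Lemma~\ref{compact}(a) this is a \emph{Novikov series}: for each $d$ and $C$, it has only finitely many terms with coefficient in $\pi^s_d$ and $\kappa\cdot\omega\ge-C$. Such series can be pushed forward to the homology of a glued manifold, and they can be multiplied there because all degrees $d$ are nonnegative. We omit the pushforward from the notation.

\begin{thm}\label{glue}
Let $X$ be closed with $H_1(X;\Z)=0$, and suppose it is glued from admissible pieces $Z_1,\dots,Z_m$. Then
\[ \BF_X=\pm\,\tau(\cF_{Z_1}\cdots\cF_{Z_m}). \]
If $d(\kappa)=0$, the coefficient of $\exp(\kappa)$ in $\cF_{Z_1}\cdots\cF_{Z_m}$ is the signed count of $M(X(R),\kappa)$ for large $R$, up to a sign independent of $\kappa$.
\end{thm}
\begin{proof}
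Fix $\kappa$ and take $R$ large. The solutions $\gamma^\#+\xi(\gamma)$ of Proposition~\ref{standard}(b) form a lift $N$ of $M(X(R),\kappa)$. We compute its framing on the part corresponding to one product $\prod N_i$.

Since $\xi$ is small and the right inverses are uniformly bounded, $\cD\oplus V$ is onto along the segment from $\gamma^\#$ to $\gamma^\#+\xi(\gamma)$. Its kernel bundle over $N$ is thus identified with $E^\#$, which extends over the contractible space $\prod C_i$. Any two contractions of $N$ in the affine configuration space are homotopic, so this extension may be used to define the framing. By Proposition~\ref{standard}(a), $E^\#\cong\bigoplus E_i$ over all of $\prod C_i$. The trivialization of $E^\#$ is therefore the sum of those of the $E_i$.

Over $\prod N_i$, compare the sequence \eqref{seq} for $N$ with the sum of the sequences for the $N_i$. The isomorphism of the middle terms commutes with the projections to $V$ up to an error which tends to $0$. On $\bigoplus TN_i$ it agrees, up to such an error, with the derivative of the gluing map. Indeed, modulo gauge directions both are close to the map which cuts off an element of $\bigoplus\ker\cD_{\gamma_i}$. For large $R$, linear interpolation between the resulting isomorphisms is a homotopy of framings.

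By Lemma~\ref{orient}, we conclude that
\[ [N]=\pm\sum_{(\fs_i)}[N(Z_1,\fs_1)]\cdots[N(Z_m,\fs_m)], \]
with a sign independent of $\kappa$. Any sign from reordering factors depends only on the parities of the $d(\fs_i)$, and these are fixed. The sum is the coefficient of $\exp(\kappa)$ in the product of the series. Now apply Lemma~\ref{PT}.
\end{proof}

\section{The proof of Theorem~\ref{knotthm}}\label{knotproof}

Let $W$ be a homology $T^2\x D^2$. The classes of $dx_1$ and $dx_2$ extend over $W$, so $\omega_0$ extends to a closed form and $W$ is a piece. Its Euler number, signature and intersection form vanish. By \eqref{dim}, $d(\fs)=0$ for all $\fs$. So $W$ is admissible, and $\cF_W$ lies in the integral domain $\Z((\exp(-[T])))$ of formal Laurent series. We fix the auxiliary data on $W$ and on $W_0=T^2\x D^2$ for the rest of the proof.

Let $(X,T)$ be as in the theorem, and identify $\bd X^\circ$ with $Y$ by $x\mapsto-x$. As $[T]\ne0$ and $H_2(X)$ is torsion free, the class of $\omega_0$ on $T^2\x D^2$ extends to $X$. So $X^\circ$ is a piece. It is admissible because
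\[ H^1(X^\circ,\bd X^\circ)=H^1(X,T^2\x D^2)=0 .\]
Theorem~\ref{glue} gives
\begin{equation}\label{two}
\BF_X=\pm\tau(\cF_{X^\circ}\cdot\cF_{W_0}),\qquad \BF_{X_W}=\pm\tau(\cF_{X^\circ}\cdot\cF_W).
\end{equation}
All the classes occurring here come from $H_2(X^\circ)$. They are therefore orthogonal to $[T]$, as asserted in the introduction, and they correspond under $H_2(X_W)\cong H_2(X)$. So it suffices to prove the following.

\begin{prop}\label{local}
There is an $A$-polynomial $P_W$ with $\cF_W=\pm P_W(t)\,\cF_{W_0}$. For $W=W_K$ one may take $P_W=\DD_K$.
\end{prop}
\begin{proof}
First take $X$ to be an elliptic $K3$ surface and $T$ a fiber in a cusp neighborhood. Let $u$ be the degree zero part of $\cF_{X^\circ}$, pushed forward to $H_2(X)$. Let
\[ P_W=\sum_{d(\kappa)=0}\sw_{X_W}(\kappa)\exp(\kappa), \]
a finite sum since $b^+=3$. As $\sw_{K3}=1$, Theorem~\ref{glue} gives $u\,\cF_{W_0}=\pm1$ and $u\,\cF_W=\pm P_W$. Hence $\cF_{W_0}\ne0$ and
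\begin{equation}\label{univ}
\cF_W=\pm P_W\,\cF_{W_0}.
\end{equation}
Decompose $P_W$ according to the cosets of $\Z[T]$ in $H_2(X)$. Both $\cF_W$ and $\cF_{W_0}$ are supported on $\Z[T]$, and the Laurent series form a domain. So $P_W$ is supported on $\Z[T]$ too. Since $[T]$ has infinite order, \eqref{univ} is an identity in $\Z((\exp(-[T])))$, and no longer refers to the $K3$ surface.

The class $[T]$ is primitive and the intersection form is even, so $P_W$ is a Laurent polynomial in $t$. It is symmetric by charge conjugation, since $(\mathrm{e}+\sign)/4=2$. For $W=W_K$, \cite[Theorem 1.5]{FS} says that $\sw_{K3_K}=\DD_K(t)$. This proves the proposition for knots.

For general $W$ it remains to show that $P_W(1)=\pm1$. Now take $(X,T)=(E(1),F)$, so that $b^+(X_W)=1$. For odd $j$ the class $j[T]$ is characteristic, with $d=0$. Let $c_j(W)$ be the coefficient of $\exp(j[T])$ in $\cF_{X^\circ}\cF_W$. It counts solutions on $X_W(R)$ for large $R$, and we must find the chamber.

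Let $h_R$ be the self-dual harmonic form of norm one with $h_R\cdot[T]>0$. The neck is a product, fibered by parallel copies of $T$, so the Cauchy--Schwarz inequality gives $h_R\cdot[T]\le CR^{-1/2}$. Since $h_R^2=1$ and the intersection form has $b^+=1$, the class of $h_R$ tends to infinity in the direction of $[T]$. Thus $\omega\cdot h_R\to+\infty$, while $j[T]\cdot h_R\to0$ and $\int\zeta\wedge h_R$ stays bounded. For each $j$ and large $R$, the perturbations $(\omega,\zeta)$ and $(-\omega,-\zeta)$ therefore lie on opposite sides of the wall, and the side containing $(\omega,\zeta)$ is the same for all $j$.

Charge conjugation and the wall crossing formula now give
\[ |c_j(W)\pm c_{-j}(W)|=1 .\]
The Novikov condition gives $c_j(W)=0$ for $j\gg0$. So $|c_j(W)|=1$ for odd $j\ll0$. For $E(1)$ itself, the invariants in this chamber are $\pm\sum_{n\ge0}t^{-(2n+1)/2}$ \cite[\S5]{FS}. By \eqref{univ}, $c_j(W)=\pm P_W(1)$ for odd $j\ll0$. Hence $P_W(1)=\pm1$.
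\end{proof}

Substituting Proposition~\ref{local} into \eqref{two}, and using that $\tau$ is additive, completes the proof of Theorem~\ref{knotthm}.

\begin{proof}[Proof of Corollary~\ref{etacor}]
The first statement follows from \eqref{two}. If we forget the circle action, $\tau[N]$ is the product of $N$ with a framed circle. The framing of this circle is the invariant framing, twisted by the loop $S^1\to SO(2k)$ of scalar multiplications on $\CC^k$. The invariant framing represents $\eta$, and the loop is $k$ times the generator of $\pi_1(SO)$. So the underlying class is $(k+1)\,\eta\,[N]$.
\end{proof}

\section{The proof of Theorem~\ref{linkthm}}\label{linkproof}

If $H_1(X^\circ;\Z)=0$, then $H_1(X;\Z)=0$ and $[T]\ne0$. So $X^\circ$ is an admissible piece, as in Section~\ref{knotproof}, and we take $\cF_{X^\circ}$ to be its series. A fiber sum is formed by gluing two such pieces. All three closed manifolds in the theorem have $H_1=0$. The second formula is therefore a case of Theorem~\ref{glue}, and the first follows from the next lemma.

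\begin{lem}\label{E1}
$\cF_{E(1)^\circ}=\pm1$.
\end{lem}
\begin{proof}
Put $Z=E(1)^\circ$. Since $H_1(Z)=0$, the map $H_2(Y)\to H_2(Z)$ is injective and its image is the radical of the intersection form. This form is negative semidefinite, and \eqref{dim} reads $d(\fs)=\kappa(\fs)^2/4$. So only classes in the radical contribute, and $\cF_Z$ is a Novikov series over $H_2(Y)$ with integer coefficients. These series form an integral domain.

Glue two copies of $Z$, with the same auxiliary data. The result is the $K3$ surface, because every orientation preserving diffeomorphism of $\bd Z$ extends over $Z$ \cite[\S8.3]{GS}. The gluing map acts trivially on $H_2(Y)$, and $H_2(Y)\to H_2(K3)$ is injective by the Mayer--Vietoris sequence. Theorem~\ref{glue} gives $\cF_Z^2=\pm1$. The leading term of a square cannot be $-1$, so $\cF_Z^2=1$ and $\cF_Z=\pm1$.
\end{proof}

Let $Z_L$ be the product of $S^1$ with the exterior of $L$. On its $j$th boundary component, take the three coordinate circles to be $S^1$, the meridian $m_j$, and the suitably oriented boundary curve of a Seifert surface. Let $\alpha$ be the cohomology class with $\alpha(m_j)=1$ for all $j$. It vanishes on the boundary curves of the Seifert surface, so $\varepsilon[dx_1]\cup\alpha$ restricts to $[\omega_0]$ on each boundary component. Thus $Z_L$ is a piece. Its Euler number, signature and intersection form vanish, so $d(\fs)=0$ for all $\fs$ and $Z_L$ is admissible. Theorem~\ref{glue} gives
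\begin{equation}\label{linkglue}
\BF_{X(X_1,\dots,X_n;L)}=\pm\tau\Bigl(\cF_{Z_L}\cdot\prod_{j=1}^n\cF_{X_j^\circ}\Bigr).
\end{equation}

To compute $\cF_{Z_L}$, take every $X_j$ to be $E(1)$. The resulting manifold $E(1)_L$ has $b^+>1$, and \cite[Theorem 1.9]{FS} states that $\sw_{E(1)_L}=\DD_L(t_1,\dots,t_n)$. By Theorem~\ref{glue} and Lemma~\ref{E1}, this is the image of $\pm\cF_{Z_L}$. Since $H_2(Y)$ injects into $H_2(E(1)^\circ)$, the Mayer--Vietoris sequence shows that $H_2(Z_L)$ injects into $H_2(E(1)_L)$. Hence
\[ \cF_{Z_L}=\pm\DD_L(t_1,\dots,t_n), \]
and \eqref{linkglue} becomes the third formula of Theorem~\ref{linkthm}.

\section{Examples with $\Pin$ symmetry}\label{pin}

Let $G=\Pin$, and let $\widetilde\R$ be its sign representation. For a spin structure, the monopole map defines a $G$-equivariant class $\BF^G_X$, where one stabilizes by $\R$, $\widetilde\R$ and the quaternions. Let $\theta\in\{S^0,S^0\}^G$ be $1$ minus the class of the map $-1$ on $S^{\widetilde\R}$. It restricts to $2$ over $S^1$ and has degree $0$ on $G$-fixed points.

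The nucleus $N(2)$ is a regular neighborhood of a cusp fiber and a section in an elliptic $K3$ surface. Its boundary is $-\Sigma(2,3,11)$. The constant coefficient of an $A$-polynomial is odd, and we write that of $P_W$ as $1-2c$.

\begin{thm}
Let $X$ be a closed spin $4$-manifold with $H_1(X;\Z)=0$ which contains $N(2)$, and let $T$ be a regular fiber in $N(2)$. Then, for a suitable orientation of $H^+(X_W)$,
\[ \BF^G_{X_W}=(1-c\,\theta)\cdot\BF^G_X .\]
In particular, $\BF^G_{X_K}$ depends on $K$ only through the constant coefficient of $\DD_K$.
\end{thm}
\begin{proof}
We follow the idea of Manolescu's computation for exotic nuclei \cite{M1}, and we use two of his results. The $G$-equivariant Floer spectrum of $\Sigma(2,3,11)$ is the unreduced suspension $\widetilde G$ of $G$ \cite[\S5]{M2}. The invariant of a manifold split along a homology sphere is the composite of the relative invariants of the two sides; this is the gluing theorem of \cite{M1}, in its $G$-equivariant form (cf.\ \cite{KLS2}).

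The manifolds $N(2)$ and $N(2)_W$ are spin, with $b_1=0$, $b^+=1$ and signature $0$. Their relative invariants are classes
\[ \psi,\ \psi_W\in\{\widetilde G,S^{\widetilde\R}\}^G \]
of degree one on $G$-fixed points. It suffices to show that $\psi_W=(1-c\theta)\psi$.

The cofibration $G_+\to S^0\to\widetilde G$ gives an exact sequence
\[ \Z=\{\Sigma G_+,S^{\widetilde\R}\}^G\to\{\widetilde G,S^{\widetilde\R}\}^G\to\{S^0,S^{\widetilde\R}\}^G .\]
By the tom Dieck splitting, the last group is $\Z$ and is detected by the degree on $G$-fixed points. So the classes of fixed point degree zero form a cyclic subgroup $A$ of the middle group. Both $\theta\psi$ and $\psi_W-(1-c\theta)\psi$ lie in $A$.

Compose with the relative invariant of $K3\setminus N(2)$ and restrict to $S^1$. This defines a homomorphism $\varphi$ from the middle group to $\Z$. With suitable orientations,
\[ \varphi(\psi)=\sw_{K3}(0)=1,\qquad \varphi(\psi_W)=\sw_{K3_W}(0)=1-2c .\]
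Since $\varphi(\theta\psi)=2$, the homomorphism $\varphi$ is nonzero on the cyclic group $A$, and hence injective on it. As $\varphi(\psi_W-(1-c\theta)\psi)=0$, the theorem follows.
\end{proof}

\end{document}
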